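\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\id}{\mathrm{id}} \newcommand{\red}{\mathrm{red}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\RR}{\mathbb{R}} \newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}} \newcommand{\GG}{\mathbb{G}}
\newcommand{\FO}{\mathbb{F}O} \newcommand{\Ll}{\mathcal{L}}
\newcommand{\Cc}{\mathcal{C}} \newcommand{\Mm}{\mathcal{M}}
\newcommand{\Uu}{\mathcal{U}} \newcommand{\Ee}{\mathcal{E}}
\newcommand{\ot}{\otimes} \newcommand{\vnot}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\ad}{ad} \DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr} \DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind} \DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\Lim}{Lim} \DeclareMathOperator*{\avg}{avg}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
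\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Quantum groups and hyperbolic lattices]{The discrete quantum groups with
the von Neumann algebra of a hyperbolic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice of isometries of a complex hyperbolic space of dimension at least $2$, or of a real hyperbolic space of dimension at least $4$. We determine all discrete quantum groups whose von Neumann algebra is isomorphic to that of $\Gamma$: they are the finitely many twists of $\Gamma$ along its finite subgroups of central type. In particular the torsion-free lattices are quantum $W^*$-superrigid. The proof uses the adjoint representation of the unknown quantum group, and a proper cocycle of $\Gamma$ which is \emph{not} weakly contained in the regular representation.
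\end{abstract}

\maketitle

\section{Introduction}

A discrete quantum group $\GG$ is described by a von Neumann algebra $\Ll(\GG)$ together with a coproduct $\Delta:\Ll(\GG)\to\Ll(\GG)\vnot\Ll(\GG)$. For a group $\Gamma$ the coproduct is $\Delta_0(u_g)=u_g\ot u_g$. A basic problem is to decide how much of $\GG$ survives when $\Delta$ is forgotten. The group $\Gamma$ is called $W^*$-superrigid if $\Ll(\Gamma)$ determines it among groups, and quantum $W^*$-superrigid if $\Ll(\Gamma)$ determines it among discrete quantum groups. The results closest to ours are the following.
\begin{enumerate}
\item The first $W^*$-superrigid groups were generalized wreath products \cite{IPV}. Rigidity among twisted group factors has recently been obtained for lattices with Property (T) \cite{OAlattices}. In the opposite direction, the free group factors are all isomorphic \cite{OAfree}.
\item The quantum notion is due to Donvil and Vaes \cite{DV}. They establish it for a family of co-induced quantum groups, and show that most of the earlier $W^*$-superrigid groups fail it.
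\end{enumerate}
As far as we know, no lattice in a simple Lie group was known to be quantum $W^*$-superrigid.

The simple Lie groups without Property (T) are, locally, $SO(n,1)$ and $SU(n,1)$. Their lattices have a proper cocycle in a non-amenable representation, which is Property (HH) of Ozawa and Popa \cite{OP}. For $SO(2,1)$ and $SO(3,1)$ the representation is weakly contained in the regular one, which is Property strong (HH). Fima and Vergnioux \cite{FV} proved the strong property for the orthogonal free quantum groups $\FO_n$. They deform the inclusion $\Delta(M)\subset M\vnot M$, identify its bimodule with the adjoint representation, and deduce strong solidity.

We apply this circle of ideas to the remaining lattices and to an unknown coproduct, and we find that the failure of weak containment makes the factor rigid. Let $\Gamma$ be any lattice, cocompact or not, in the isometry group of $\mathbb H^n_\CC$, $n\geq2$, or of $\mathbb H^n_\RR$, $n\geq4$. A finite group $\Sigma$ is of \emph{central type} if one of its twisted group algebras $\CC_\mu\Sigma$ is a full matrix algebra. Each such pair $(\Sigma,\mu)$ with $\Sigma\subset\Gamma$ defines a twist $\Gamma_\mu$, which is a discrete quantum group with the same von Neumann algebra as $\Gamma$. In Theorem~\ref{thm_main} and Corollary~\ref{cor_main} we prove that:
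\begin{enumerate}
\item every discrete quantum group $\GG$ with $\Ll(\GG)\simeq\Ll(\Gamma)$ is one of the finitely many $\Gamma_\mu$, and the isomorphism respects the coproducts up to an inner automorphism and a character of $\Gamma$;
\item $\Gamma$ is quantum $W^*$-superrigid if and only if it has no non-trivial finite subgroup of central type. This holds in particular when $\Gamma$ is torsion-free.
\end{enumerate}
The only group in the list is $\Gamma$, so that $W^*$-superrigidity is included. The method stops at Property strong (HH): it says nothing about $\mathbb H^3_\RR$, nor about the isomorphism problem for the factors $\Ll(\FO_n)$.

Section~\ref{sec_ad} studies the adjoint representation of $\GG$. In Section~\ref{sec_HH} we deduce that $\Delta(u_g)$ is essentially supported, in its first leg, on elements of the same length as $g$. In Section~\ref{sec_bdry} this yields a noncommutative M\"obius transformation of the boundary, which turns out to be classical. Section~\ref{sec_rigid} concludes.

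Several ideas are borrowed. The analysis of an unknown coproduct comes from \cite{IPV}. Looking for an equivariant copy of the Lie group in a coupling is Furman's strategy \cite{Furman}, used for integrable couplings of real hyperbolic lattices in \cite{BFS}; noncommutative couplings appear in \cite{IPR}. The relation between cohomology and decay of coefficients in rank one was exploited by Shalom \cite{Shalom}. Section~\ref{sec_bdry} is a noncommutative counterpart of Sullivan's measurable rigidity \cite{Sullivan}, and its conclusion is akin to Goswami's theorem on quantum symmetries of manifolds \cite{Goswami}.

\section{Notation}

Let $X$ be $\mathbb H^n_\CC$, $n\geq2$, or $\mathbb H^n_\RR$, $n\geq4$, with maximal sectional curvature $-1$. Its volume entropy is $Q=2n$, resp.\ $Q=n-1$, so that $Q>2$. We put $G=\mathrm{Isom}(X)$ and denote by $G^\circ$ its identity component. We fix $o\in X$, with stabilizer $K$, and put $|g|=d(o,go)$. The visual probability measure on $\partial X$ is $\nu$, and $\bar X=X\cup\partial X$.

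The Laplacian acts on the $K$-fixed vectors of any unitary representation of $G$. We write its spectral values as $s(Q-s)$, with $s\in[0,Q/2]$ or $\mathrm{Re}\,s=Q/2$. The average over $KgK$ then acts by the spherical function $\varphi_s(g)$. For $0\leq s<Q/2$ we have $e^{-s|g|}\leq\varphi_s(g)\leq C_se^{-s|g|}$, and $|\varphi_{s'}|\leq\varphi_s$ if $s\leq\mathrm{Re}\,s'\leq Q/2$.

We fix a lattice $\Gamma\subset G$ and a fundamental domain $D$ for its left action, up to null sets, which is right $K$-invariant. We normalize $\vol(D)=1$ and put $\Gamma_r=\{g\in\Gamma:|g|\leq r\}$. Uniform averages are denoted $\avg$. We use the following facts.
\begin{itemize}
\item Finite index subgroups of $\Gamma$ have trivial centralizer in $G$. Hence $M=\Ll(\Gamma)$ is a $\mathrm{II}_1$ factor, with trace $\tau$.
\item The measures $e^{-Qr}\sum_{g\in\Gamma_r}\delta_{go}$ on $\bar X$ converge to a positive multiple of $\nu$ \cite[Chapter~4]{Roblin}.
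\item The action of $\Gamma$ on $\partial X$ is amenable, $\Gamma$ is weakly amenable \cite{CH}, and $M$ is strongly solid: the normalizer of a diffuse amenable subalgebra generates an amenable algebra \cite{Sinclair,CS,PV}.
\end{itemize}

\medskip

Throughout, $\GG$ is a discrete quantum group with $\Ll(\GG)=M$, and $\Delta$ is its coproduct. We follow the conventions of \cite{FV}, except that scalar products are linear on the left. By uniqueness of the trace, $(\tau\ot\tau)\Delta=\tau$. A faithful idempotent state is the Haar state, so $\GG$ is unimodular with Haar state $\tau$. We put
\[
N=M\vnot M,\qquad \theta_g=\Delta(u_g)=\sum_{h\in\Gamma}u_h\ot\theta_g(h),\qquad p(g,h)=\|\theta_g(h)\|_2^2 .
\]
By invariance of $\tau$ and density of $(1\ot M)\Delta(M)$, the $\theta_g$ form an orthonormal basis of $L^2(N)$ as a left $1\ot M$-module. So do the $u_h\ot1$. Therefore
\begin{equation}\label{eq_stoch}
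\sum_hp(g,h)=\sum_gp(g,h)=1 .
\end{equation}

\medskip

We need three inequalities in the $L^2$-space of a tracial von Neumann algebra. For vectors $\xi,\eta$, positive vectors $a,b$, and a trace preserving conditional expectation $E$,
\begin{gather}
|\langle\xi,\eta\rangle|^2\leq\langle|\xi|,|\eta|\rangle\,\langle|\xi^*|,|\eta^*|\rangle,\label{eq_cs}\\
\langle a,b\rangle\leq\langle E(a^2)^{1/2},E(b^2)^{1/2}\rangle,\label{eq_mono}\\
\||\xi|-|\eta|\|_2\leq\sqrt2\,\|\xi-\eta\|_2 .\label{eq_ay}
\end{gather}
The first is the Cauchy--Schwarz inequality, after writing $\xi=|\xi^*|^{1/2}v|\xi|^{1/2}$ and likewise for $\eta$. For the others see \cite{Petz} and \cite{AY}. Finally, $\omega$ is a free ultrafilter on $\mathbb N$, and $H^\omega$ is the Hilbert space ultrapower of $H$.

\section{The adjoint representation of $\GG$}\label{sec_ad}

Let $\sigma$ be the representation $g\mapsto\Ad\theta_g$ of $\Gamma$ on $L^2(N)$. We show that it is weakly mixing on the orthogonal complement of $1$, and that its coefficients decay quickly along weakly null sequences.

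\subsection{Decay of coefficients}

For a representation $\pi$ of $\Gamma$ on $H$, we realize $\Ind\pi$ on $L^2(D;H)$. Vectors are extended to $G$ by $\xi(\gamma x)=\pi(\gamma)\xi(x)$, and $G$ acts by right translations.

\begin{definition}
Let $0<a\leq1$ and $w_a(g)=e^{-(Q-a)|g|}$. A unitary representation $\pi$ of $G$ has \emph{decay $a$} if $\int_G|\langle\pi(g)\xi,\eta\rangle|w_a(g)\,dg<\infty$ for all $\xi,\eta$. A representation of $\Gamma$ has decay $a$ if the induced representation does.
\end{definition}

By uniform boundedness, decay $a$ means that $\|\pi(f)\|$ is bounded over all compactly supported $f$ with $|f|\leq w_a$. Hence it passes to weakly contained representations. It excludes the spectral parameters $s\in[0,a]$. Since $Q>2$ we have $\|\lambda(w_1)\|=\int w_1\varphi_{Q/2}<\infty$. So \emph{tempered representations, i.e.\ those weakly contained in the regular one, have decay $1$}.

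\begin{lemma}\label{lem_dom}
Let $H$, $H'$ be representations of $\Gamma$. Let $A,A':H\to H'$ be continuous, equivariant, norm preserving maps, not necessarily linear. Assume that
\[
|\langle\xi,\eta\rangle|^2\leq\langle A\xi,A\eta\rangle\langle A'\xi,A'\eta\rangle
\]
for all $\xi,\eta$, with both factors non-negative. If $H'$ has decay $a$, so does $H$.
\end{lemma}

\begin{proof}
Apply $A$, $A'$ pointwise to functions on $G$. By the Cauchy--Schwarz inequality the hypothesis passes to the induced representations. Each coefficient of $\Ind H$ is thus bounded by the geometric mean of two coefficients of $\Ind H'$.
\end{proof}

The \emph{continuous ultraproduct} of a sequence of representations of $G$ is the closed subspace of the ultraproduct spanned by the bounded sequences whose orbit maps are equicontinuous.

\begin{lemma}\label{lem_ind}
Let $\pi_k$ be representations of $\Gamma$. The continuous ultraproduct of the $\Ind\pi_k$ is the direct sum of a tempered representation and of a representation which embeds, by pointwise ultralimits, into $\Ind(\prod_\omega\pi_k)$.
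\end{lemma}

\begin{proof}
Consider the closed invariant subspace spanned by the sequences supported in some compact subset of $\Gamma\backslash G$ independent of $k$. After convolution with an element of $C_c(G)$, such a sequence consists of uniformly bounded and equicontinuous functions on $G$. Its pointwise ultralimit then has the right norm, and this gives the embedding.

A vector in the orthogonal complement is represented by functions supported deeper and deeper in the cusps. Let $\Gamma^j$ be the finitely many cusp groups. The coefficient of such a vector is a limit, uniformly on compact sets, of coefficients of $\bigoplus_j\Ind_{\Gamma^j}^G\pi_k$. These representations are tempered because the $\Gamma^j$ are amenable.
\end{proof}

\subsection{Weak mixing}

For a unitary corepresentation $v=(v_{kl})$ of $\GG$, the adjoint representation on $L^2(M)$ is given by $\ad(v_{kl})x=\sum_jv_{kj}xv_{lj}^*$. We use the following identification from \cite[Section~4.2]{FV}, whose proof only needs unimodularity. The $\Delta(M)$-bimodule $L^2(N)$ is isomorphic to $L^2(M)\ot L^2(M)$, with left action $(\lambda\ot\ad)\Delta$ and right action on the first leg. The subspace $L^2(\Delta(M))$ corresponds to $L^2(M)\ot1$.

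\begin{proposition}\label{prp_wm}
Every finite dimensional $\sigma$-invariant subspace $F$ is contained in $\CC1$.
\end{proposition}

\begin{proof}
The closed span of $F\Delta(M)$ is a sub-bimodule of finite right dimension. Its projection is an element $T\in M\vnot B(L^2(M))$, and $T_0=(\tau\ot\id)(T)$ is of trace class. Put $A=(\id\ot\ad)(v)$. Since $T$ commutes with the left action, $A_{13}T_{23}A_{13}^*=v_{12}^*T_{23}v_{12}$. Applying $\tr\ot\tau\ot\id$, with $\tr$ normalized, we get
\[
(\tr\ot\id)(A(1\ot T_0)A^*)=T_0 .
\]
In $L^2(\tr\ot\Tr)$, the vector $A(1\ot T_0)A^*$ thus has the same norm as its projection $1\ot T_0$, so they are equal. Hence $T_0$ commutes with $\ad$.

Let $Jx=S(x)^*$, where $S$ is the antipode. This is an antilinear, trace preserving $*$-automorphism with $Jv_{kl}=v_{lk}$. The operator $\ad'(v_{kl}):x\mapsto\sum_iv_{ik}^*xv_{il}$ therefore equals $J\ad(v_{kl})^*J$. Write $T_0=\sum_j\langle\,\cdot\,,x_j\rangle x_j$ and put $y=\sum_jJx_j\ot x_j\in L^2(N)$. The commutation of $T_0$ with $\ad(v_{kl})$ reads
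\[
(1\ot\ad(v_{kl}))y=(\ad'(v_{kl})\ot1)y .
\]
Equivalently $v_{13}y_{23}v_{13}^*=v_{12}^*y_{23}v_{12}$, which says that $y$ commutes with $\Delta(M)$. As $M$ is a factor, $E_{\Delta(M)}(y)$ is a scalar. For $v$ irreducible and non-trivial we obtain
\[
0=\langle y,\Delta(v_{ii})\rangle=\sum_{j,k}|\langle x_j,v_{ki}\rangle|^2 .
\]
So all $x_j$ are scalars, and $F\subset L^2(\Delta(M))$. We conclude because the non-trivial conjugacy classes of $\Gamma$ are infinite.
\end{proof}

\subsection{Weak containment at infinity}

The next lemma transfers the Akemann--Ostrand property from $\Gamma$ to $\GG$. For two groups, such a transfer is due to Ding and Peterson \cite{DP}.

\begin{lemma}\label{lem_ao}
Let $\mathcal H\subset L^2(N)^\omega\ominus L^2(N)$ be a $\Delta(M)$-sub-bimodule on which both actions are normal. Then $\sigma^\omega$ is tempered on $\mathcal H$.
\end{lemma}

\begin{proof}
Given a Hilbert space $L$, let $\Ee$ be the orthogonal complement of $\ell^2(\Gamma)\ot L^\omega$ in $(\ell^2(\Gamma)\ot L)^\omega$. Multiplication by $g\mapsto f(go)$, for $f\in C(\bar X)$, defines a representation of $C(\partial X)$ on $\Ee$. It is covariant for left translations, and it commutes with right translations and with $1\ot B(L)$. By amenability of the boundary action, $C(\partial X)$ and the left translations generate an injective von Neumann algebra $\mathcal A$.

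Let $\Ee'\subset\Ee$ be the subspace where the left and right actions of $M$ on the first leg are normal. Let $\mathcal B\subset B(\Ee')$ be the $C^*$-algebra generated by this right action and by $1\ot B(L)$. Compression to $\Ee'$ is a normal completely positive map $\mathcal A\to\mathcal B'$. The left action of $M$ on $\Ee'$ factors through it, because $M$ is a direct summand of the von Neumann algebra generated by the left translations whenever $\Ee'\neq0$. Since $\mathcal A$ is semidiscrete, the action of $M\odot\mathcal B$ on $\Ee'$ is continuous for the minimal norm.

Take now $L=L^2(M)^{\ot3}$, and let $C^*_\red(\GG)$ act on both sides of $\Ee'$ through the iterated coproduct. The left action is $(\lambda\ot\pi)\Delta$ and the right action is $\pi'$, for commuting representations $\pi,\pi'$ with values in $\mathcal B$. The unitary $(\id\ot\pi)(V)$, where $V$ is the multiplicative unitary of $\GG$, conjugates $\lambda\ot1$ to $(\lambda\ot\pi)\Delta$ and commutes with $1\ot\pi'$. Hence the action of $C^*_\red(\GG)\odot C^*_\red(\GG)^\op$ on $\Ee'$ is min-continuous. The same holds for the space $\Ee''$ defined with the last of the four legs instead of the first.

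The isometry $\Delta\ot\Delta:L^2(N)\to L^2(M)^{\ot4}$ is bimodular. By invariance of $\tau$, the vectors in its range induce multiples of $\tau$ on the first and on the last leg, on both sides. If $P$ is the projection onto finitely many coefficient spaces of $\GG$, then
\[
(P\ot1\ot1\ot P)(\Delta\ot\Delta)=(\Delta\ot\Delta)(P\ot P).
\]
So $\Delta\ot\Delta$ maps weakly null sequences into $\Ee'+\Ee''$. Thus $C^*_\red(\GG)\odot C^*_\red(\GG)^\op$ acts min-continuously on $\mathcal H$.

Finally, $M$ has the weak$^*$ completely bounded approximation property. So $C^*_\red(\GG)$ has the completely bounded approximation property \cite{KR} and is exact. By \cite[Lemma~9.2.9]{BO} and normality, min-continuity extends to $M\odot M^\op$. Restricting to the unitaries $u_g$ gives the result.
\end{proof}

With $L=\CC$, the first paragraph of the proof also shows that the conjugation representation of $\Gamma$ on $L^2(M)^\omega\ominus L^2(M)$ is tempered, since it is covariant for $C(\partial X)$.

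\begin{theorem}\label{thm_ad}
The representation $\sigma^\omega$ on $L^2(N)^\omega\ominus L^2(N)$ has decay $1$.
\end{theorem}

\begin{proof}
Let $\mathcal J$ be the algebra of bounded sequences in $\Delta(M)$ with $\lim_\omega\|x_k\|_2=0$. Let $P_l$, $P_r$ be the projections onto the closures of $\mathcal JL^2(N)^\omega$ and $L^2(N)^\omega\mathcal J$. They commute with each other and with $\sigma^\omega$, and they split $L^2(N)^\omega$ into four subspaces $\mathcal H_{ij}$, on which $P_l=i$ and $P_r=j$.

The space $\mathcal H_{00}$ contains $L^2(N)$, and both actions of $\Delta(M)$ on it are normal. So $\mathcal H_{00}\ominus L^2(N)$ is tempered by Lemma~\ref{lem_ao}. Vectors in the three other subspaces satisfy $\lim_\omega\|\xi_k\|_1=0$.

On $\mathcal H_{11}$ consider $\xi\mapsto E_{\Delta(M)}(\xi^*\xi)^{1/2}$ and $\xi\mapsto E_{\Delta(M)}(\xi\xi^*)^{1/2}$. The resulting sequences also tend to $0$ in $L^1$, so they lie in $L^2(M)^\omega\ominus L^2(M)$. By \eqref{eq_cs}, \eqref{eq_mono} and Lemma~\ref{lem_dom}, $\mathcal H_{11}$ has decay $1$.

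If $\xi\in\mathcal H_{ij}$ with $i\neq j$, then $|\xi^*|\in\mathcal H_{ii}$ and $|\xi|\in\mathcal H_{jj}$, and both are orthogonal to $L^2(N)$. We conclude by \eqref{eq_cs} and Lemma~\ref{lem_dom}.
\end{proof}

\section{Property (HH) and the length of $\Delta(u_g)$}\label{sec_HH}

Choose $x\in D$ and $g$ in the shell $S_r=\{r\leq|g|\leq r+1\}\subset G$, uniformly and independently. Let $m_r(\gamma)$ be the probability that $xg\in\gamma D$. Put
\[
q_r(h)=\sum_\gamma m_r(\gamma)p(\gamma,h),\qquad Z(t,r)=\sum_hq_r(h)e^{-t|h|}.
\]
We have $m_r(\gamma)\leq\vol(S_r)^{-1}$. By \eqref{eq_stoch}, $q_r$ is a probability measure bounded by $Ce^{-Qr}$. Counting lattice points, we get
\begin{equation}\label{eq_count}
q_r(\Gamma_{r-L})\leq Ce^{-QL},\qquad Z(t,r)=O(e^{-tr})\quad\text{for }0<t<Q .
\end{equation}
We will show that the second estimate is sharp.

\subsection{A deformation}

The function $\psi(g)=\log\cosh|g|$ is conditionally of negative type \cite{FH}. Let $\Gamma\curvearrowright Y$ be the associated Gaussian action. The algebra $L^\infty(Y)$ is generated by a cocycle of centered real Gaussian variables $b(h)$, with variance $\psi(h)/2$.

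The covariance of $h\cdot b(k)$ and $b(k')$ is a mixed second difference of $\log\cosh d(x,y)$. In the projective ball model it is also a mixed second difference of $\log|1-\langle x,y\rangle|$. Hence it is $O(e^{-|h|})$ for fixed $k,k'$. The same bound follows for the coefficients of the Wick polynomials of positive degree, which span a dense subspace of $L^2(Y)\ominus\CC$.

We put $\tilde N=(L^\infty(Y)\rtimes\Gamma)\vnot M$ and use the Gaussian deformation, as in \cite{Sinclair}. It is the one-parameter group $(\alpha_\varepsilon)$ which fixes $L^\infty(Y)\vnot M$ and maps $u_h\ot1$ to $e^{i\varepsilon b(h)}u_h\ot1$. The change of sign $b\mapsto-b$ gives an involution $\beta$ of $\tilde N$ which fixes $N$ and satisfies $\beta\alpha_\varepsilon=\alpha_{-\varepsilon}\beta$. Let $\sigma^\circ$ be the representation $\Ad\theta_g$ on $L^2(\tilde N)\ominus L^2(N)$.

\begin{lemma}\label{lem_chaos}
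If $Z(1,r)=O(e^{-a'r})$ for some $a'>a$, then $\sigma^\circ$ has decay $a$. In particular $\sigma^\circ$ has decay $1/2$.
\end{lemma}

\begin{proof}
We may assume $a'<Q/2$. Take $\xi=fu_k\ot y$, with $f$ a Wick polynomial of positive degree and $y\in M$. Then
\[
|\langle\theta_g\xi,\xi\theta_g\rangle|\leq C\sum_he^{-|h|}\sqrt{p(g,h)\,p(g,k^{-1}hk)}\leq C'\sum_he^{-|h|}p(g,h).
\]
So $\pi=\Ind\sigma^\circ$ has a total set of vectors $\eta$ for which the average of $|\langle\pi(g)\eta,\eta\rangle|$ over $S_r$ is $O(e^{-a'r})$.

We now argue as in \cite{CHH}. Let $f$ be compactly supported with $|f|\leq w_a$. The function $w_a^{*2j}$ is radial, and on each shell it varies by a factor which is bounded independently of $j$. Therefore
\[
\langle\pi(f^**f)^j\eta,\eta\rangle\leq C_\eta\int w_a^{*2j}\varphi_{a'}=C_\eta\Big(\int w_a\varphi_{a'}\Big)^{2j}.
\]
Letting $j\to\infty$ we get $\|\pi(f)\|\leq\int w_a\varphi_{a'}<\infty$. The last assertion follows from \eqref{eq_count}.
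\end{proof}

We consider the representations of $\Gamma$ on $L^2(\tilde N)$ given by
\[
\rho_\varepsilon(g)\xi=\alpha_\varepsilon(\theta_g)\,\xi\,\alpha_{-\varepsilon}(\theta_g)^* ,
\]
and keep the same letters for the induced representations. The antiunitary $\xi\mapsto\beta(\xi)^*$ commutes with $\rho_\varepsilon$. The constant function $1$ on $D$ is $K$-fixed, and
\begin{equation}\label{eq_coef}
\avg_{g\in S_r}\langle\rho_\varepsilon(g)1,1\rangle=\sum_hq_r(h)e^{-\varepsilon^2\psi(h)} .
\end{equation}
Given $\varepsilon_k\to0$, let $\Uu$ be the continuous ultraproduct of the $\Ind\rho_{\varepsilon_k}$. The constant sequences from $H_0=L^2(D;L^2(N))$ form a subrepresentation of $\Uu$, equal to $\Ind\sigma$.

\begin{lemma}\label{lem_limit}
If $\sigma^\circ$ has decay $a$, so does $\Uu\ominus H_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_ind} it suffices to treat the representation $\prod_\omega\rho_{\varepsilon_k}$ of $\Gamma$ on $L^2(\tilde N)^\omega\ominus L^2(N)$. On this space $(\sigma\oplus\sigma^\circ)^\omega$ has decay $a$, by Theorem~\ref{thm_ad} and the hypothesis.

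The two representations agree on the closure of the sequences which are bounded in operator norm. The orthogonal complement of that closure consists of the sequences with $\lim_\omega\|\xi_k\|_1=0$. There, the maps
\[
(\xi_k)\mapsto(\alpha_{\varepsilon_k}(|\xi_k|)),\qquad(\xi_k)\mapsto(\alpha_{-\varepsilon_k}(|\xi_k^*|))
\]
intertwine $\prod_\omega\rho_{\varepsilon_k}$ with $(\sigma\oplus\sigma^\circ)^\omega$, and their values are orthogonal to $L^2(N)$. We apply \eqref{eq_cs} and Lemma~\ref{lem_dom}.
\end{proof}

\begin{lemma}\label{lem_eigen}
There is $s_0>0$ such that $\Ind(\sigma\oplus\sigma^\circ)\ominus\CC1$ has no spectral parameter in $[0,s_0]$. For small $\varepsilon>0$, the spectral subspace of $\Ind\rho_\varepsilon$ for $[0,s_0]$ is spanned by one unit vector $\xi_\varepsilon=\beta(\xi_\varepsilon)^*$, with parameter $s(\varepsilon)>0$. Moreover $\xi_\varepsilon\to1$ and $s(\varepsilon)\to0$ as $\varepsilon\to0$.
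\end{lemma}

\begin{proof}
By Lemmas~\ref{lem_chaos} and~\ref{lem_limit}, $\Uu\ominus H_0$ has decay $1/2$. With Proposition~\ref{prp_wm}, this shows that the invariant vectors of $\Uu$ are the scalars. Taking $\varepsilon_k=0$, we see that $\Ind(\sigma\oplus\sigma^\circ)\ominus\CC1$ has no almost invariant vectors. This gives $s_0<1/2$.

For any $\varepsilon_k\to0$, a sequence of unit vectors in the spectral subspaces for $[0,s_0]$ defines a vector of $\Uu$ with spectrum in $[0,s_0]$, hence a multiple of $1$. So these subspaces have dimension at most one for small $\varepsilon$. As $1$ is almost invariant, they are non-zero and $s(\varepsilon)\to0$. We normalize $\langle\xi_\varepsilon,1\rangle>0$, which gives the symmetry and the convergence of $\xi_\varepsilon$. Finally $s(\varepsilon)\neq0$, because \eqref{eq_coef} tends to $0$ as $r\to\infty$.
\end{proof}

\subsection{A cocycle}

Rescaling the eigenvectors produces a cocycle whose coefficients decay no faster than $e^{-|g|}$. The reversing symmetry $\beta$ forces it out of $H_0$.

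\begin{proposition}\label{prp_slow}
The representation $\sigma^\circ$ does not have decay $1$.
\end{proposition}

\begin{proof}
Take positive $\varepsilon_k\to0$. Write $\xi_k$, $s_k$ for the data of Lemma~\ref{lem_eigen}, and put
\[
\lambda_k=s_k(Q-s_k),\qquad c_k(g)=\lambda_k^{-1/2}(\rho_{\varepsilon_k}(g)\xi_k-\xi_k).
\]
Then $\|c_k(g)\|^2=2(1-\varphi_{s_k}(g))/\lambda_k$ converges locally uniformly to $2\Psi(|g|)$. Here $\Psi$ is the smooth radial function on $X$ which vanishes at $o$ and satisfies $\mathrm{div}\,\mathrm{grad}\,\Psi=1$. So the $c_k$ define a cocycle $c:G\to\Uu$. It is right $K$-invariant, and it is smooth as a map on $X$ since its squared distances are. Let $c_0$ be its component in $H_0$. We claim that $c_0=0$.

The symmetry of $\xi_k$ gives $c_0(g)=c_0(g)^*$. Consider the $K$-fixed vector $z_k=\alpha_{\varepsilon_k}(|\xi_k|)$ of $\tilde\sigma=\Ind(\sigma\oplus\sigma^\circ)$. By \eqref{eq_ay} we have $\|\tilde\sigma(g)z_k-z_k\|=O(\lambda_k^{1/2})$. By the spectral gap of Lemma~\ref{lem_eigen}, $z_k=a_k1+\lambda_k^{1/2}\zeta_k$ with $a_k\to1$ and $\zeta_k$ bounded in $L^2$. Now
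\[
\alpha_{\varepsilon_k}\big(\xi_k^*c_k(g)+c_k(g)^*\xi_k+\lambda_k^{1/2}c_k(g)^*c_k(g)\big)=\lambda_k^{-1/2}\big((\tilde\sigma(g)z_k)^2-z_k^2\big).
\]
We pair this identity in $L^1$ with $y\in L^\infty(D)\odot N$, and use $\xi_k\alpha_{-\varepsilon_k}(y)\to y$ in $L^2$. In the limit we obtain $2c_0(g)=2(\sigma(g)\zeta-\zeta)$, where $\zeta$ is the weak limit of the projections of the $\zeta_k$ onto $H_0$. On the other hand,
\[
\int_Kc_k(k'g)\,dk'=\lambda_k^{-1/2}(\varphi_{s_k}(g)-1)\xi_k\to0 .
\]
Hence $\int_K\sigma(k'g)\zeta\,dk'=\zeta$. By strict convexity $\zeta$ is invariant, which proves the claim.

Let $\eta_i\in\Uu\ominus H_0$ be the derivatives of $c$ at $o$ along an orthonormal basis. The coefficients $\langle g\eta_i,\eta_j\rangle$ are the mixed second derivatives of $-\Psi(d(x,y))$ at $(go,o)$. Put $r=|g|$, and choose a totally geodesic plane of curvature $-1$ through $o$ and $go$. In the direction of this plane orthogonal to the geodesic, the mixed derivative equals $\Psi'(r)/\sinh r$. Since $\Psi'(r)$ is the volume of the ball of radius $r$ divided by the area of its boundary, we get
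\[
\sum_{i,j}|\langle g\eta_i,\eta_j\rangle|\geq Ce^{-|g|}\qquad(|g|\geq1)
\]
with $C>0$. This is not integrable against $w_1$. So $\Uu\ominus H_0$ does not have decay $1$, and Lemma~\ref{lem_limit} concludes.
\end{proof}

\begin{theorem}\label{thm_tight}
We have
\[
\lim_{L\to\infty}\ \limsup_{r\to\infty}\ \avg_{g\in\Gamma_r}\sum_{||h|-r|>L}p(g,h)=0 .
\]
\end{theorem}

\begin{proof}
Let $\varepsilon$ be small, $t=\varepsilon^2$ and $s=s(\varepsilon)$. By Lemma~\ref{lem_eigen}, the quantity \eqref{eq_coef} equals
\[
\langle\xi_\varepsilon,1\rangle^2\avg_{S_r}\varphi_s+O(e^{-s_0r}).
\]
It also lies between $Z(t,r)$ and $2^tZ(t,r)$. Suppose $s>t$. H\"older's inequality between $Z(t,r)=O(e^{-sr})$ and $Z(2,r)=O(e^{-2r})$ then gives $Z(1,r)=O(e^{-a'r})$ with $a'>1$. This contradicts Lemma~\ref{lem_chaos} and Proposition~\ref{prp_slow}. Hence $s\leq t$, and
\[
\liminf_{r\to\infty}\sum_hq_r(h)e^{-t(|h|-r)}\geq(2e)^{-t}\langle\xi_\varepsilon,1\rangle^2 .
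\]
The right-hand side tends to $1$ as $\varepsilon\to0$. By \eqref{eq_count}, the positive part of $e^{-t(|h|-r)}-1$ has $q_r$-integral $O(t)$, uniformly in $r$. Therefore $\limsup_rq_r\{|h|>r+1/t\}$ tends to $0$ with $t$. Together with \eqref{eq_count}, this is the statement with $m_r$ in place of the uniform measure on $\Gamma_r$.

To pass to the latter, use a compact subset of $D$ of positive measure. It yields constants $R$, $C$ such that $e^{-Q|\gamma|}\leq C\sum_jm_j(\gamma)$, where $j\geq0$ runs over the integers within $R$ of $|\gamma|$. For fixed $L'$, the uniform measure on $\Gamma_r$ is thus dominated outside $\Gamma_{r-L'}$ by a bounded combination of measures $m_j$ with $|j-r|$ bounded. The set $\Gamma_{r-L'}$ has proportion $O(e^{-QL'})$.
\end{proof}

\section{The boundary}\label{sec_bdry}

Let $H=L^2(N)$, with trace vector $\xi_0$. Let $\Mm\simeq B(\ell^2(\Gamma))\vnot M^\op$ be the commutant of the left action of $1\ot M$. It contains the left multiplications $\mathsf l(h)$ by $u_h\ot1$, the right multiplications $\mathsf r(g)$ by $\theta_g^*$, and the projection $e$ onto $L^2(1\ot M)$. We normalize $\Tr(e)=1$. The projections $e_{h,g}=\Ad(\mathsf l(h)\mathsf r(g))(e)$ satisfy
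\[
\sum_he_{h,g}=\sum_ge_{h,g}=1,\qquad\langle e_{h,g}\xi_0,\xi_0\rangle=p(g,h).
\]
By Proposition~\ref{prp_wm}, only scalars in $\Mm$ commute with both $\mathsf l$ and $\mathsf r$.

Suppose that the $\mathsf r(\Gamma)$-conjugates of each of two projections $e',e''\in\Mm$ form a partition of unity. For $y\in\Mm\cap\mathsf r(\Gamma)'$ we then have, as in \cite{IPR},
\begin{equation}\label{eq_fund}
\Tr(e'y^*y)=\sum_g\|\mathsf r(g)e''\mathsf r(g)^*ye'\|_{2,\Tr}^2=\Tr(e''yy^*).
\end{equation}
So $\Tr(e\,\cdot\,)$ is a faithful $\Ad\mathsf l$-invariant tracial state on $\Mm\cap\mathsf r(\Gamma)'$. The same holds with $\mathsf l$ and $\mathsf r$ exchanged.

\medskip

We view $X$ as the set of negative lines in $\RR^{n,1}$ or $\CC^{n,1}$. Let $\Cc$ be the set of non-zero isotropic vectors modulo scalars of modulus one. Writing $x=e^t(1,\xi)$ identifies $\Cc$ with $\partial X\times\RR$. We identify $\partial X$ with the section $t=0$, and functions on $\partial X$ with functions on $\Cc$ independent of $t$.

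The action of $G$ on $\Cc$ commutes with translations in $t$. It preserves the function $B(x,y)=|\langle x,y\rangle|$ and a measure $dx$ proportional to $e^{Qt}d\nu\,dt$. For $f\in C_c(\Cc)$ put $f_r(g)=f(\xi_g,|g|-r)$, where $\xi_g$ is the direction of $go$ seen from $o$. For $k\in\Gamma$, the difference $(k\cdot f)_r-k\cdot(f_r)$ tends to $0$ uniformly. By equidistribution we can normalize $dx$ so that $e^{-Qr}\sum_gf_r(g)\to\int f\,dx$.

\subsection{Spectral measures on the cone}

Fix a translation invariant mean $\Lim_r$ at $+\infty$, which we apply in the weak operator topology. For non-negative $f,F\in C_c(\Cc)$, the operator
\[
\Lim_r\ e^{-Qr}\sum_{h,g}f_r(h)F_r(g)\,e_{h,g}
\]
is positive, and it is bounded both by $\|f\|_\infty\int F$ and by $\|F\|_\infty\int f$. By the first bound it has the form $\int F(x)P_x(f)\,dx$, for a measurable field of positive $\Mm$-valued measures $P_x$ on $\Cc$ with $P_x(\Cc)\leq1$. By the second bound, $\int P_x(f)\,dx\leq\int f$.

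By invariance of the mean, $P_{(\xi,t)}$ is the translate of $P_\xi$ by $t$. Moreover
\begin{equation}\label{eq_equiv}
\Ad(\mathsf l(k)\mathsf r(g))(P_x(f))=P_{gx}(k\cdot f).
\end{equation}
Theorem~\ref{thm_tight} gives $P_x(\Cc)\xi_0=\xi_0$. The operator $P_x(\Cc)$ commutes with $\mathsf l(\Gamma)$ and $1\ot M$, for which $\xi_0$ is cyclic. Hence $P_x(\Cc)=1$. We denote by $\Phi_\xi:C(\partial X)\to\Mm$ the restriction of $P_\xi$.

\begin{lemma}\label{lem_mult}
For almost every $\xi$, the map $\Phi_\xi$ is a $*$-homomorphism.
\end{lemma}

\begin{proof}
For $f\in C(\bar X)$ put $T_g(f)=\sum_hf(ho)e_{h,g}$. Each $T_g$ is a $*$-homomorphism. We first show that
\begin{equation}\label{eq_hankel}
\lim_{r\to\infty}\ \sup_{\gamma\in\Gamma}\ \avg_{g\in\Gamma_r}\|(T_{g\gamma}(f)-T_g(f))\xi_0\|^2=0 .
\end{equation}
The norm in question is $\|A\theta_g\|$, where $A=T_\gamma(f)-T_1(f)$. Let $p_R$ be the projection onto $\ell^2(\Gamma_R)\ot L^2(M)$, with $R=r+L$. By Theorem~\ref{thm_tight} we can replace $\theta_g$ with $p_R\theta_g$, for $L$ large and fixed, at a small cost independent of $\gamma$. Computing $\Tr(p_RA^*Ap_R)$ in the two bases of the module $H$, we get
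\[
\sum_{g\in\Gamma}\|Ap_R\theta_g\|^2=\sum_{k\in\Gamma_R}\|A(u_k\ot1)\|^2=\sum_hp(\gamma,h)\sum_{k\in\Gamma_R}|f(kho)-f(ko)|^2 .
\]
The Gromov products at $o$ satisfy $(ko\,|\,kho)=|k|-(k^{-1}o\,|\,ho)$. By equidistribution, and because $\nu$ has no atoms, all $k\in\Gamma_R$ but a proportion $o(1)$ satisfy $|k|\geq3R/4$ and $(k^{-1}o\,|\,ho)\leq R/2$, uniformly in $h$. So the inner sum is $o(e^{QR})$ uniformly in $h$. This proves \eqref{eq_hankel}.

Put $\Phi^g(f)=\int\Phi_\xi(f)\,d(g\nu)(\xi)$. The definition of $P$ and Theorem~\ref{thm_tight} give
\[
\Phi^g(f)=\Lim_r\avg_{\gamma\in\Gamma_r}T_{g\gamma}(f)
\]
for $g=1$, and then for all $g$ by \eqref{eq_equiv}. By convexity, \eqref{eq_hankel} implies
\[
\avg_{g\in\Gamma_r}\|(\Phi^g(f)-T_g(f))\xi_0\|^2\to0 .
\]

Consider the non-negative function $\delta(\xi)=\langle\Phi_\xi(|f|^2)\xi_0,\xi_0\rangle-\|\Phi_\xi(f)\xi_0\|^2$. We have
\[
\int\delta\,d(g\nu)\leq\langle\Phi^g(|f|^2)\xi_0,\xi_0\rangle-\|\Phi^g(f)\xi_0\|^2 .
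\]
With $T_g$ in place of $\Phi^g$ the right-hand side vanishes. So its average over $\Gamma_r$ tends to $0$. The measures $\avg_{\Gamma_r}g\nu$ converge weakly to $\nu$. Their densities are uniformly bounded, by comparison with the average over a ball of $G$, which equals $\nu$. Hence $\delta=0$ almost everywhere.

Thus the positive operator $\Phi_\xi(|f|^2)-\Phi_\xi(f)^*\Phi_\xi(f)\in\Mm$ kills $\xi_0$ for all $f$. By \eqref{eq_equiv} it kills all $\mathsf l(k)\xi_0$, so it is zero.
\end{proof}

By the lemma, $C(\partial X)$ lies in the multiplicative domain of $P_\xi$. Put $J_\xi=P_\xi(e^{-Qt})$, at first as a quadratic form. The inequality $\int P_x(f)\,dx\leq\int f$ reads
\begin{equation}\label{eq_jac}
\int\Phi_\xi(f)J_\xi\,d\nu(\xi)\leq\int f\,d\nu\qquad(f\in C(\partial X)_+).
\end{equation}
So for almost every $\xi$, $J_\xi$ is a densely defined, injective, positive self-adjoint operator. It is affiliated with $\Mm$ and commutes with $\Phi_\xi$.

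Let $E_\xi$ be the joint spectral measure on $\Cc$ of $\Phi_\xi$ and $-Q^{-1}\log J_\xi$. Let $E_{(\xi,t)}$ be its translate by $t$. Elements of $G$ multiply $e^{-Qt}$ by functions on $\partial X$, so the projection valued measures $E_x$ still satisfy \eqref{eq_equiv}.

For $\mathrm{Re}\,s=Q/2$, let $\kappa_s$ be the representation of $G$ on the functions $f(\xi)e^{-st}$, with $f\in L^2(\nu)$. This is the spherical principal series. It is unitary and tempered, irreducible under $G^\circ$, and not square integrable. By \eqref{eq_jac}, the formula
\[
U_s(f\ot\zeta)(\xi)=E_\xi(fe^{-st})\zeta
\]
defines a non-zero contraction $U_s\in B(L^2(\nu))\vnot\Mm$. By \eqref{eq_equiv} it intertwines the two representations
\[
\kappa_s(k)\ot\mathsf l(k)\mathsf r(g)\qquad\text{and}\qquad\kappa_s(g)\ot\mathsf l(k)\mathsf r(g)
\]
of $\Gamma\times\Gamma$.

\begin{lemma}[cf. \cite{CSt}]\label{lem_schur}
An element $T\in B(L^2(\nu))\vnot\Mm$ which commutes with one of these two representations is a scalar.
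\end{lemma}

\begin{proof}
The two cases are symmetric, and we treat the first. Then $T\in B(L^2(\nu))\vnot\mathcal P$, with $\mathcal P=\Mm\cap\mathsf r(\Gamma)'$. Sending $f$ to the function
\[
x\mapsto(\kappa_s(x)^{-1}\ot1)T(\kappa_s(x)f\ot1)
\]
on $G$ defines a $G$-map $\kappa_s\to\kappa_s\ot\Ind L^2(\mathcal P)$.

A non-trivial irreducible representation $\pi$ of $G^\circ$ has a dense set of coefficients in some $L^p$, $p<\infty$ \cite{Cowling}. Those of $\kappa_s$ lie in $L^{2+\varepsilon}$ for all $\varepsilon>0$. Hence $\kappa_s\ot\pi$ is contained in a multiple of the regular representation. By disintegration this remains true for any $\pi$ without invariant vectors.

So our map takes its values in $\kappa_s\ot(\Ind L^2(\mathcal P))^{G^\circ}$. By irreducibility $T\in1\ot\mathcal P$. Then $T$ commutes with both $\mathsf l$ and $\mathsf r$, so it is a scalar.
\end{proof}

Hence $U_s^*U_s$ and $U_sU_s^*$ are scalars. The first one does not depend on $s$. After multiplying all $J_\xi$ by one constant, every $U_s$ is unitary, and
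\begin{equation}\label{eq_mp}
\int_\Cc E_x(f)\,dx=\int_\Cc f\,dx .
\end{equation}
For $s\neq Q/2$, let $I_s:\kappa_s\to\kappa_{\bar s}$ be the Knapp--Stein intertwiner \cite{KS}. It is a non-zero multiple of a unitary, and off the diagonal it has the kernel $B(\xi,\eta)^{-\bar s}$. Lemma~\ref{lem_schur} yields
\begin{equation}\label{eq_ks}
U_{\bar s}(I_s\ot1)U_s^*=c_s\,(I_s\ot1),\qquad|c_s|=1 .
\end{equation}

\subsection{Commutativity}

For $x,y\in\Cc$, let $Z_{x,y}\subset\Cc\times\Cc$ be the complement of the union of the open rectangles $O\times O'$ with $E_x(O)E_y(O')=0$. By compactness, $E_x(S)E_y(S')=0$ for any compact rectangle $S\times S'$ disjoint from $Z_{x,y}$.

\begin{lemma}\label{lem_moebius}
For almost every $(x,y)$, we have $B(x',y')=B(x,y)$ for all $(x',y')\in Z_{x,y}$.
\end{lemma}

\begin{proof}
Any $k\in C_c^\infty(\Cc\times\Cc)$ is an absolutely convergent sum $\sum f_i\ot f_i'$. The formula $k\cdot T=\sum E_x(f_i)TE_y(f_i')$ defines an action of this algebra on $\Mm$. If $k\cdot1=0$, then $k$ vanishes on $Z_{x,y}$. Indeed every $f\ot f'$ supported near a point where $k\neq0$ is a multiple of $k$.

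Let $f,f'\in C_c^\infty(\Cc)$ have supports with disjoint projections on $\partial X$. We pair \eqref{eq_ks} with the vectors
\[
\eta\mapsto F'(\eta)E_\eta(f')\zeta',\qquad\xi\mapsto F(\xi)E_\xi(\bar f)\zeta ,
\]
where $F,F'\in C(\partial X)$ have disjoint supports. The unitaries $U_s$ carry multiplication by a function on $\partial X$ to its image under $\Phi$. So on both sides $I_s$ only enters through a smooth part of its kernel. Expanding that kernel in rank one operators, we obtain, for almost every $(x,y)=(\xi,\eta)$,
\[
\big[(f\ot f')(B^{-\bar s}-c_sB(x,y)^{-\bar s})\big]\cdot1=0 .
\]
Taking absolute values and translating in $t$, we get $Z_{x,y}\subset\{B=B(x,y)\}\cup\{B=0\}$.

It remains to exclude $\{B=0\}$, which is the preimage of the diagonal of $\partial X$. Fix $x$, arbitrary $f,f'\in C_c^\infty(\Cc)$, and $\delta>0$. Take a smooth function $\chi$ equal to $1$ near $0$ and to $0$ on $[\delta,\infty[$. When $B(x,y)>\delta$, the operator $T_y=[(f\ot f')\chi(B)]\cdot1$ is supported over the diagonal. Hence, for any sufficiently fine Borel partition $(A)$ of $\partial X$,
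\[
T_y=\sum_AE_x(1_A)T_yE_y(1_A)=\sum_AE_x(f1_A)E_y(f'1_A).
\]
By \eqref{eq_mp},
\[
\int_{B(x,y)>\delta}\|T_y^*\zeta\|^2dy\leq\max_A\|f'1_A\|_2^2\;\|f\|_\infty^2\|\zeta\|^2 .
\]
Refining the partition gives $T_y=0$ almost everywhere on this set. As $f$, $f'$ and $\delta$ are arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem_comm}
For almost every $(x,y)$, the spectral measures $E_x$ and $E_y$ commute.
\end{lemma}

\begin{proof}
Let $f\in C_c(\Cc)$. It suffices to find, for any $x_1\neq x_2$ in $\Cc$, neighbourhoods $S$, $S'$ of these points such that $E_x(S)E_y(f)E_x(S')=0$. We take them in a countable basis of compact neighbourhoods. By Lemma~\ref{lem_moebius}, the operator valued measure $\mu_y=E_x(S)E_y(\cdot)E_x(S')$ is supported in
\[
\{y':B(x,y)\in B(S,y')\cap B(S',y')\}.
\]
If $x_1$ and $x_2$ lie over the same boundary point, this set misses the support of $f$ when $S$, $S'$ are small.

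Otherwise, choose $S$, $S'$ with disjoint projections on $\partial X$, so that the support of $\mu_y$ is compact. Shrinking $S$, we find an open set $O\subset\partial X$ around the projection of $x_1$ such that $B(x',z)<B(x'',z)$ for all $x'\in S$, $x''\in S'$, $z\in O$. Then, for almost every $y$, the measure $\mu_y$ vanishes on $O\times\RR$. For $F\in C_c^\infty(O)$ and $\zeta\in H$ this gives
\[
(1\ot E_x(S))\,U_s(F\ot E_x(S')\zeta)=0 .
\]
By \eqref{eq_ks}, the same holds with $U_{\bar s}$ and $I_sF$ in place of $U_s$ and $F$. Hence, for almost every $y$,
\[
\int B(y',z)^{-\bar s}\,d\mu_y(y')=0\qquad(z\in O).
\]
This holds for a countable dense set of $s$ on the line $\mathrm{Re}\,s=Q/2$, and the left-hand side is entire in $\bar s$. So $\int B(y',z)^{2j}d\mu_y(y')=0$ for all integers $j\geq0$ and all $z\in O$. By analyticity in $z$, this holds for all $z\in\partial X$.

For fixed $j$, the functions $B(\cdot,z)^{2j}$ span an invariant subspace of the polynomials of bidegree $(j,j)$ on the isotropic cone; in the real case, read degree $2j$. These polynomials form an irreducible module, namely that of harmonic polynomials. So the span over all $j$ and $z$ is a unital $*$-algebra which separates the points of $\Cc$. By the Stone--Weierstrass theorem, $\mu_y=0$.
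\end{proof}

\begin{theorem}\label{thm_taut}
There is a spectral measure $\Pi$ on $G$, with values in $\Mm$, such that $\Ad(\mathsf l(k)\mathsf r(g))(\Pi(A))=\Pi(kAg^{-1})$ for all $k,g\in\Gamma$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem_comm}, the operators $\int F(x)E_x(f)\,dx$ generate an abelian von Neumann algebra $L^\infty(\mathcal Z)$. So $E_x(f)(z)=f(\phi_z(x))$ for a measurable family of maps $\phi_z:\Cc\to\Cc$. By Lemma~\ref{lem_moebius}, almost every $\phi_z$ preserves $B$ almost everywhere.

The map $x\mapsto B(\cdot,x)^2$ embeds $\Cc$ as a spanning subset of a finite dimensional space. On that space $B^2$ extends to a non-degenerate bilinear form. Choose a generic basis $(y_i)$ in $\Cc$. The $\phi_z(y_i)$ have the same Gram matrix, and $\phi_z(x)$ is determined by its products with them. Hence $\phi_z$ agrees almost everywhere with a linear map.

This continuous map preserves $B$, so it induces a cross-ratio preserving embedding of $\partial X$ into itself. Such an embedding comes from an isometry $a_z\in G$ \cite{Bourdon}. Since $a_z$ also preserves $B$, it agrees with $\phi_z$ on $\Cc$. We put $\Pi(A)=1_{\{z:\,a_z\in A\}}$. Equivariance follows from \eqref{eq_equiv}.
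\end{proof}

\section{Superrigidity}\label{sec_rigid}

\subsection{The coproduct up to unitary conjugacy}

\begin{lemma}\label{lem_leg}
There are $a\in G$ normalizing $\Gamma$ and unitaries $y_g\in M$ such that the family $(\theta_g)$ is unitarily conjugate in $N$ to $(u_{aga^{-1}}\ot y_g)$.
\end{lemma}

\begin{proof}
Let $D'$ be a Borel set of representatives for $\Gamma\backslash G$. The $\mathsf l(\Gamma)$-conjugates of $\Pi(D')$ form a partition of unity, so $\Tr\Pi(D')=1$ by \eqref{eq_fund}. Let $v\in\Mm$ be a partial isometry from $\Pi(D')$ to $e$. The unitary $\sum_h\mathsf l(h)v\mathsf l(h)^*$ commutes with the left action of $N$, so it is a right multiplication. After conjugating $\theta$ by a unitary of $N$ we may therefore assume $\Pi(D')=e$. Then $e_{h,g}=\Pi(hD'g^{-1})$.

If $A$ is left $\Gamma$-invariant, $\Pi(A)$ commutes with $\mathsf l(\Gamma)$ and $e$. So it is the right multiplication by an element of $1\ot M$. These elements generate an abelian algebra $1\ot\mathcal D$ normalized by the $\theta_g$, and we write $d\mapsto g(d)$ for the resulting action. A minimal projection of $\mathcal D$ would have a finite orbit. By Proposition~\ref{prp_wm}, $\mathcal D$ is either diffuse or trivial.

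Suppose that it is diffuse. We have $\theta_g(h)d=g(d)\theta_g(h)$ for $d\in\mathcal D$. The operator $ee_{h,g}e=\Pi(D'\cap hD'g^{-1})$ acts on $L^2(1\ot M)$ as right multiplication by $\theta_g(h)\theta_g(h)^*$. So these elements form a partition of unity in $\mathcal D$. By the intertwining relation, so do the $\theta_g(h)^*\theta_g(h)$. Thus $\sum_h\theta_g(h)$ is a unitary normalizing $\mathcal D$. It follows that $\theta_g\in M\vnot\mathcal R$, where $\mathcal R=\mathcal N_M(\mathcal D)''$ is amenable by strong solidity.

Consequently the $\Delta(M)$-bimodule $L^2(N)$ is weakly contained in $L^2(N)\ot_{M\ot1}L^2(N)$. The latter is a multiple of the coarse bimodule, by invariance of $\tau$ and density of $\Delta(M)(M\ot1)$. Since $L^2(N)$ contains the trivial bimodule, $M$ would be amenable, which is false.

So $\mathcal D=\CC$, and $\Pi$ is carried by one coset $\Gamma a$, with $a\in D'$. This coset is right $\Gamma$-invariant. Hence $a\Gamma a^{-1}\subset\Gamma$, with equality by comparing covolumes. Finally $ee_{h,g}=0$ unless $h=aga^{-1}$.
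\end{proof}

\begin{proposition}\label{prp_conj}
After multiplying the $u_g$ by a character of $\Gamma$, there is a unitary $\Omega\in N$ such that $\Delta=\Ad\Omega\circ\Delta_0$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem_leg} also applies to the opposite coproduct. So a unitary of $N$ conjugates $u_{aga^{-1}}\ot y_g$ to some $y'_g\ot u_{bgb^{-1}}$. This unitary is an invariant vector in a tensor product of two representations of $\Gamma$. Hence the representation $x\mapsto u_{bgb^{-1}}xy_g^*$ on $L^2(M)$ has a non-zero finite dimensional invariant subspace, with an orthonormal basis $(x_i)$.

The $x_ix_j^*$ span a finite dimensional conjugation invariant subspace of $L^1(M)$, so they are scalars. Thus there is only one $x_i$, and it is a unitary. We obtain a character $\chi$ and a unitary $\Omega$ with
\[
\Delta(u_g)=\chi(g)\,\Omega(u_{aga^{-1}}\ot u_{bgb^{-1}})\Omega^* .
\]

By coassociativity, some unitary of $\Ll(\Gamma^3)$ intertwines, up to a character, the conjugates of the diagonal embedding of $\Gamma$ by $(a^2,ba,b)$ and by $(a,ab,b^2)$. Any element of its Fourier support does the same on a finite index subgroup. Since such subgroups have trivial centralizer, the first and last coordinates give $a,b\in\Gamma$. We absorb $u_a\ot u_b$ into $\Omega$, and replace $u_g$ by $\chi(g)u_g$.
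\end{proof}

\subsection{Twists}

We recall the twists of finite groups, in the form which goes back to Wassermann \cite{Wassermann}. Let $\Sigma\subset\Gamma$ be finite, and let $\mu$ be a scalar $2$-cocycle with $\CC_\mu\Sigma\simeq M_k(\CC)$. Denote the canonical unitaries of $\CC_\mu\Sigma$ by $t_g$.

Choose a unitary $W^\mu\in M_k(\CC)\ot\CC\Sigma$ such that $W^{\mu*}(t_g\ot1)W^\mu=t_g\ot u_g$. Then
\[
W^\mu_{12}W^\mu_{13}\,(\id\ot\Delta_0)(W^\mu)^*
\]
commutes with the first leg, so it equals $1\ot\Omega_\mu$. The element $\Omega_\mu\in\CC\Sigma\ot\CC\Sigma$ is a unitary $2$-cocycle for $\Delta_0$. The coproduct $\Delta_\mu=\Ad\Omega_\mu\circ\Delta_0$ still has $\tau$ as an invariant state: this is classical on $\CC\Sigma$, and clear on the other double cosets of $\Sigma$. It defines the discrete quantum group $\Gamma_\mu$, and $\Ll(\Gamma_\mu)=\Ll(\Gamma)$.

The last step follows the treatment of dual cocycles in \cite[Section~3]{IPV} and \cite{DC}.

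\begin{theorem}\label{thm_main}
Let $\Gamma$ be a lattice in the isometry group of $\mathbb H^n_\CC$, $n\geq2$, or of $\mathbb H^n_\RR$, $n\geq4$. Let $\GG$ be a discrete quantum group with $\Ll(\GG)=\Ll(\Gamma)$. Then there are a pair $(\Sigma,\mu)$ as above, a character $\chi$ of $\Gamma$ and a unitary $w\in\Ll(\Gamma)$ such that
\[
u_g\mapsto\chi(g)\,wu_gw^*
\]
is an isomorphism of quantum groups from $\Gamma_\mu$ onto $\GG$.
\end{theorem}

\begin{proof}
We start from Proposition~\ref{prp_conj}. The diagonal copy of $M$ in $\Ll(\Gamma^3)$ has trivial relative commutant. So coassociativity gives
\[
\Omega_{23}(\id\ot\Delta_0)(\Omega)=c\,\Omega_{12}(\Delta_0\ot\id)(\Omega)
\]
for a scalar $c$. Let $V_0=\sum_g1_{\{g\}}\ot u_g$, so that $\Delta_0(x)=V_0(x\ot1)V_0^*$. Put $W=\Omega V_0\in B(\ell^2(\Gamma))\vnot M$. Then
\begin{equation}\label{eq_proj}
(\id\ot\Delta_0)(W)=c\,\Omega_{23}^*W_{12}W_{13}.
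\end{equation}
Since $\Delta_0$ is cocommutative, $T\mapsto W^*(T\ot1)W$ is a coaction of $(M,\Delta_0)$ on $B(\ell^2(\Gamma))$.

Its fixed point algebra is the range of a normal conditional expectation, so it has a minimal projection $p$. On $pB(\ell^2(\Gamma))p$ the coaction is ergodic, and each non-zero spectral subspace is spanned by a unitary. This type I factor is therefore a twisted group von Neumann algebra of a subgroup $\Sigma\subset\Gamma$. Having a finite trace, it is a matrix algebra $\CC_\mu\Sigma$.

The unitaries $W(p\ot1)$ and $W^\mu$ implement the same coaction. Hence $W(p\ot1)=(1\ot w)W^\mu$ for a unitary $w\in M$. By \eqref{eq_proj}, $\Omega=c\,(w\ot w)\Omega_\mu\Delta_0(w)^*$. This means that $\Delta\circ\Ad w=\Ad(w\ot w)\circ\Delta_\mu$.
\end{proof}

\begin{corollary}\label{cor_main}
Let $\Gamma$ be as in Theorem~\ref{thm_main}.
\begin{enumerate}
\item Only finitely many discrete quantum groups have a von Neumann algebra isomorphic to $\Ll(\Gamma)$, and $\Gamma$ is the only group among them.
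\item $\Gamma$ is quantum $W^*$-superrigid if and only if it has no non-trivial finite subgroup of central type.
\end{enumerate}
\end{corollary}

\begin{proof}
The lattice $\Gamma$ has finitely many conjugacy classes of finite subgroups, and each $H^2(\Sigma,\mathbb T)$ is finite. So there are finitely many $\Gamma_\mu$. Both assertions now follow if we show that $\Delta_\mu$ is cocommutative only when $\Sigma$ is trivial.

In that case $(\Omega_\mu)_{21}^*\Omega_\mu$ commutes with $\Delta_0(M)$, so it is a scalar. Hence $W^\mu_{12}$ and $W^\mu_{13}$ commute up to a scalar, which is $1$ as one sees by applying the co-unit to the last two legs. The $*$-algebra generated by the first leg of $W^\mu$ is then abelian. Its commutant in $M_k(\CC)$ is the fixed point algebra $\CC1$. Therefore $k=1$.
\end{proof}

\begin{remark}
Both alternatives in (2) occur within one commensurability class. The image of $U(n,1;\ZZ[i])$ in $PU(n,1)$ contains $(\ZZ/2\ZZ)^2$, which is of central type. So this lattice is not quantum $W^*$-superrigid, while its torsion-free subgroups of finite index are.
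\end{remark}

\begin{remark}
The inequality $Q>2$ makes tempered coefficients decay faster than those of the cocycle of Proposition~\ref{prp_slow}. Some such restriction is necessary: by \cite{OAfree}, Theorem~\ref{thm_main} fails for free lattices of $\mathbb H^2_\RR$. For $\mathbb H^3_\RR$, and for $\FO_n$ by \cite{FV}, the cocycle is itself tempered, and these cases are not settled here.
\end{remark}

\end{document}
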